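# Equivalence of deterministic pushdown automata is elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that language equivalence of deterministic pushdown automata (DPDAs) is decidable in triply exponential time, and in doubly exponential time for automata without ε-moves. The best previous bound, due to Stirling (2002), is a tower of exponentials whose height grows with the input. We also obtain an elementary bound on the length of a shortest word distinguishing two DPDAs. The proof is self-contained and does not use Sénizergues' decidability theorem.

## 1. Introduction

How long can two small DPDAs agree before they differ? Pighizzini [10] proved that a unary DPDA of size $s$ has an equivalent deterministic finite automaton with at most $2^s$ states. Hence inequivalent unary DPDAs differ on a word of at most exponential length. Chistikov and Majumdar [3] later proved that unary equivalence is P-complete. They identified the complexity over general alphabets as the main remaining question.

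### Previous results

The general equivalence problem was posed by Ginsburg and Greibach [4] in 1966. Sénizergues [11] proved it decidable in 1997. Stirling [13] gave a primitive recursive algorithm, and Jančar [7] gave an explicit bound in the non-elementary class TOWER. To our knowledge this has remained the best upper bound; see [8, Table 1]. The best known lower bound is P-hardness.

Sénizergues [12] showed that an elementary bound on the length of words avoiding Zimin patterns would give an elementary algorithm. Carayol and Göller [2] proved that no such bound exists.

Better results are known for subclasses. Equivalence is in P for simple grammars [5], NL-complete for deterministic one-counter automata [1], and in coNP for DPDAs with a fixed number of turns [12]. For *real-time* DPDAs, those without ε-moves, decidability predates the general result [9], but we know of no earlier elementary bound.

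### New results

Put $\exp_1(x)=2^x$ and $\exp_{k+1}(x)=2^{\exp_k(x)}$. Our DPDAs accept by final state and may have arbitrary ε-moves.

**Theorem.** Let $M_1,M_2$ be DPDAs of total description length $n$.

1. Whether $L(M_1)=L(M_2)$ can be decided in deterministic time $\exp_3(n^{O(1)})$.
2. If $L(M_1)\ne L(M_2)$, some word of length at most $\exp_4(n^{O(1)})$ belongs to exactly one of the two languages.
3. If both automata are real-time, these bounds improve to $\exp_2(n^{O(1)})$ and $\exp_3(n^{O(1)})$, respectively.

In particular, a smallest DPDA equivalent to a given one can be computed in triply exponential time, by testing all shorter descriptions.

### Method and credit

The algorithm derives consequences of the assumption that the automata are equivalent. Its work is divided into *tasks*. A task examines a finite top part of a stack and treats the rest as unknown. The unknown part is accessed through $K$ variables, called *exits*. When a task finds an equation for a new exit, it records the equation in a *table*. The number of equations in a table is its *rank*, which is at most $K$.

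Several ingredients come from earlier proofs. We use equivalence levels and the elimination of variables by equations, as in [6, 7, 11, 13]. Our *shapes* are a form of the replacement, or balancing, technique that goes back to Valiant [14] and is central to those papers.

The difficulty is that a task of low rank may need tasks of high rank, so the sizes at different ranks can feed back into one another. The new ingredient prevents this. We divide stacks into segments, each carrying a table. When a task of rank $k$ records an equation, it merges the segments of rank at most $k+1$, while the other segments keep their higher ranks. The data of each rank are then polynomially bounded in the data of lower ranks. Iterating a polynomial $K$ times gives an elementary bound.

## 2. Behaviours and shapes

### 2.1 Normal form

A *system* has finite sets $Q,\Sigma,\Gamma$ of states, letters and stack symbols, with a distinguished symbol $Z\in\Gamma$. Stacks are written with the top on the left. A *head* is a pair $qX\in Q\times\Gamma$. Every head is of one of two kinds.

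- A *silent* head has a single rule $qX\to p$, which pops $X$ without reading.
- A *reading* head has an output $o(qX)\in\{0,1\}$ and, for each $a\in\Sigma$, exactly one rule $qX\xrightarrow{a}p\alpha$, where $|\alpha|\le2$.

All heads $qZ$ are reading. The system is *real-time* if it has no silent heads.

An *environment* is an infinite stack $\delta\in\Gamma^*Z^\omega$. A *behaviour* is a function $\Sigma^*\to\{0,1\}$. The behaviour $[\![q\delta]\!]$ maps $u$ to the output of the head reached from $q\delta$ by reading $u$ and making all possible silent moves.

The following normalization is standard.

**Lemma 1.** From $M_1,M_2$ one can compute in polynomial time a system with states $q_1,q_2$ such that $[\![q_iZ^\omega]\!]$ is the characteristic function of $L(M_i)$. If both DPDAs are real-time, so is the system.

*Proof.* Take the disjoint union of the automata. Add a bottom marker $Z$ that is never removed, and send missing moves to a rejecting sink. Add a flag to the state recording whether a final state has been visited since the last letter was read, or since the start. Let $q_iZ$ set up the initial configuration of $M_i$ by an ε-move.

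The ε-run from a head, on a one-symbol stack, either empties the stack, stops at a head with no ε-move, or diverges. The emptying heads and their resulting states are computed by a least fixed point. For any other head, simulate the run, skipping the subruns of emptying heads. Within $|Q||\Gamma|$ rounds, the simulation stops or repeats a head, and a repetition means divergence.

Make the emptying heads silent. If the run stops, give the original head the flag and the letter moves of the configuration reached. If it diverges, use its eventual flag as output and send every letter to the sink. All right-hand sides have polynomial length.

Finally, introduce a stack symbol $[\alpha]$ for each single symbol and each nonempty suffix $\alpha$ of a right-hand side. If silent moves empty $q\alpha$, make $q[\alpha]$ silent, with the same resulting state. Otherwise they lead to some $pX\alpha'$ with $pX$ reading. Give $q[\alpha]$ the output of $pX$. For each rule $pX\xrightarrow{a}p'\beta$, give it the rule $q[\alpha]\xrightarrow{a}p'[\beta][\alpha']$, omitting empty brackets. ∎

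Fix such a system, and let $s=|Q|+|\Sigma|+|\Gamma|$.

A word $u$ *pops* a head $A$ *to* $p$ if the run from the one-symbol configuration $A$ reads $u$ and, after silent moves, has empty stack and state $p$. Every word has at most one prefix that pops $A$. Whenever some word pops $A$ to $p$, fix a shortest one, $w(A,p)$. For a silent head this word is empty.

Let $m$ be the maximum of $1$ and the lengths of these words. A nonempty shortest popping word consists of a letter followed by at most two shorter shortest popping words. Ordering the lengths therefore gives

$$m\le 2^{|Q|^2|\Gamma|}. \tag{1}$$

The same recursion computes the words in time polynomial in $s$ and $m$. Put

$$d=2m+2.$$

### 2.2 Levels and shapes

For behaviours $f,g$, define

$$\operatorname{lev}(f,g)=\min\{|u|:f(u)\ne g(u)\},\qquad (f/v)(u)=f(vu),$$

where $\min\emptyset=\infty$. We have

$$\operatorname{lev}(f,h)\ge\min(\operatorname{lev}(f,g),\operatorname{lev}(g,h)),\qquad
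\operatorname{lev}(f/v,g/v)\ge\operatorname{lev}(f,g)-|v|.$$

For a reading head $A$ and a behaviour $f$, define a behaviour $A[f]$ as follows.

- If $u=u_1u_2$ and $u_1$ pops $A$ to $p$, then $A[f](u)=f(w(A,p)u_2)$.
- If no prefix of $u$ pops $A$, then $A[f](u)$ is the output reached from $A$ on $u$.

We say that $f$ *has shape* $A$ if $A[f]=f$. The behaviour of any configuration with head $A$ has shape $A$. Write

$$\operatorname{lev}(A:f)=\operatorname{lev}(A[f],f).$$

**Lemma 2.** Suppose that $g$ has shape $A$, and let $\ell=\operatorname{lev}(f,g)$.

(a) $\operatorname{lev}(A:f)\ge\ell$.

(b) Suppose that $\operatorname{lev}(A:f)>\ell$. Then every shortest word separating $f$ and $g$ has a prefix of length at most $m$ that pops $A$ to some state $p$. For $w=w(A,p)$ we have $\operatorname{lev}(f/w,g/w)=\ell-|w|$.

*Proof.* If $A[f](u)\ne A[g](u)$, then $u=u_1u_2$, where $u_1$ pops $A$ to some $p$. With $w=w(A,p)$,

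$$f(wu_2)\ne g(wu_2),\qquad |w|\le|u_1|. \tag{2}$$

Thus $\operatorname{lev}(A[f],A[g])\ge\ell$. Since $A[g]=g$, this gives (a).

For (b), let $u$ be a separating word of length $\ell$. Then $A[f](u)=f(u)\ne g(u)=A[g](u)$, so (2) applies. Minimality of $u$ forces $|w|=|u_1|$, and both claims follow. ∎

### 2.3 Testing a shape

We associate finitely many tests with each reading head $A$. Take a rule $A\xrightarrow{a}p_0X_1\cdots X_k$, an index $0\le i\le k$, and states $p_1,\dots,p_i$ for which the following word is defined:

$$v=a\,w(p_0X_1,p_1)\cdots w(p_{i-1}X_i,p_i). \tag{3}$$

- If $i<k$ and $B=p_iX_{i+1}$ is reading, then $(v,B)$ is a *shape test*. Its level on $f$ is $\operatorname{lev}(B:f/v)$.
- If $i=k$, then $(v,w)$, with $w=w(A,p_k)$, is an *equality test*. Its level on $f$ is $\operatorname{lev}(f/v,f/w)$.

Since $k\le2$, there are $s^{O(1)}$ tests, and all their words have length less than $d$.

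**Lemma 3.** Let $\ell=\operatorname{lev}(A:f)$.

(a) Every test of $A$ has level at least $\ell-d$ on $f$.

(b) If $\ell<\infty$ and $f(\varepsilon)=o(A)$, some test of $A$ has level less than $\ell$ on $f$.

*Proof.* Put $g=A[f]$. For a shape test $(v,B)$, the run from $A$ on $v$ reaches a configuration with head $B$, so $g/v$ has shape $B$. For an equality test $(v,w)$, we have $g/v=f/w$. Now (a) follows from $\operatorname{lev}(f/v,g/v)\ge\ell-|v|$ and Lemma 2(a).

In (b) we have $\ell\ge1$. Choose a letter $a$ with $\operatorname{lev}(f/a,g/a)=\ell-1$, and suppose that every shape test has level at least $\ell$. Starting from $v=a$, extend a word of the form (3) one factor at a time, keeping $\operatorname{lev}(f/v,g/v)<\ell$. If the next head is silent, the new factor is empty. If it is reading, Lemma 2(b) supplies the factor. When $i=k$, we have an equality test of level less than $\ell$. ∎

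## 3. Terms and assertions

Let $W$ be the set of all suffixes of words occurring in tests, including $\varepsilon$. For a real-time system, take $W=\{\varepsilon\}$ instead. An *exit* is a symbol $[q,w]$ with $q\in Q$ and $w\in W$. The number $K$ of exits satisfies

$$K\le s^{O(1)}m\quad\text{in general},\qquad K=|Q|\quad\text{in the real-time case}. \tag{4}$$

A *term* is either an exit or a *proper term* $q\alpha$, where $\alpha$ is a nonempty stack and the head of $q\alpha$ is reading. The length of $q\alpha$ is $|\alpha|$, and exits have length $0$. A term is *short* if its length is less than $d$, and *long* otherwise.

Define $\operatorname{run}(q\alpha,w)$ by reading $w$ from $q\alpha$ and making all possible silent moves. If the stack is or becomes empty, in state $p$ with a suffix $w'$ unread, the result is $[p,w']$. Otherwise it is the proper term reached. For proper $T$, write $T\cdot w=\operatorname{run}(T,w)$.

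A stack $\gamma$ is placed under a term by

$$(q\alpha)\gamma=q\alpha\gamma,\qquad [q,w]\gamma=\operatorname{run}(q\gamma,w).$$

We also allow terms whose stack is an environment. Appending to an infinite stack has no effect.

For an environment $\delta$, put $[\![T]\!]_\delta=[\![T\delta]\!]$. In particular, $[\![[q,w]]\!]_\delta=[\![q\delta]\!]/w$. The definitions give

$$[\![T\cdot w]\!]_\delta=[\![T]\!]_\delta/w,\qquad
[\![T\gamma]\!]_\delta=[\![T]\!]_{\gamma\delta}. \tag{5}$$

We use $T\cdot w$ only when $w$ is a letter, or when $T$ is long and $w$ is a test word. The unread suffix of any resulting exit therefore belongs to $W$. In the real-time case, this holds because fewer than $d$ letters cannot empty a long stack.

There are three kinds of *assertion*.

| Assertion | Its level $\operatorname{lev}_\delta$ in environment $\delta$ |
|---|---|
| an equation $S\approx T$ | $\operatorname{lev}([\![S]\!]_\delta,[\![T]\!]_\delta)$ |
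| a shape assertion $A:T$, with $A$ a reading head | $\operatorname{lev}(A:[\![T]\!]_\delta)$ |
| the contradiction $\bot$ | $-1$ |

Equations are unordered. An assertion is *short* if all its terms are short, so $\bot$ is short. We obtain $e\gamma$ from an assertion $e$ by placing $\gamma$ under each term. By (5),

$$\operatorname{lev}_\delta(e\gamma)=\operatorname{lev}_{\gamma\delta}(e). \tag{6}$$

## 4. The algorithm

### 4.1 Tables and annotated stacks

The algorithm creates named objects called *tables*. Initially there is only the empty table $\varnothing$.

A *segment* is a pair $\langle\sigma,\alpha\rangle$ consisting of a table name and a word $\alpha\in\Gamma^+$. Informally, it records that the stack below $\alpha$ satisfies the assumptions from which $\sigma$ was derived. Its *suffixes* are the segments $\langle\sigma,\alpha'\rangle$ with $\alpha'$ a nonempty suffix of $\alpha$.

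An *annotated stack* consists of a word, its *loose part*, on top of a sequence of segments. Annotations do not affect behaviours or levels.

A move removes the top symbol from the loose part or, if that is empty, from the top segment. Emptied segments are deleted. All symbols written by the move become loose. Consequently:

- Reading a letter lengthens the loose part by at most $2$.
- A silent move does not lengthen the loose part.
- No move changes the stack below a surviving segment.

A table $\sigma$ is a partial map from exits to proper annotated terms with empty loose part. Its *equations* are $x\approx\sigma(x)$ for $x\in\operatorname{dom}\sigma$. Its *rank* is $|\operatorname{dom}\sigma|\le K$. The rank of a segment is the rank of its table. Tables never change after creation.

### 4.2 Tasks

The algorithm maintains a growing *pool* of segments, initially $\{\langle\varnothing,X\rangle:X\in\Gamma\}$.

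A *task* is a triple $\tau=(\sigma,A,U)$, where $A$ is a reading head and $U$ is a long unannotated term that can be written as

$$U=q\beta\alpha,\qquad |\beta|\le3d,\qquad \langle\sigma,\alpha\rangle\text{ in the pool}.$$

We call $\beta\alpha$ its *start stack*. Its rank is the rank of $\sigma$. Every such triple is a task, so new tasks appear as the pool grows.

Each task $\tau$ has a set $D(\tau)$ of annotated assertions, initially empty. It may also acquire one *successor table* $\tau^+$.

There is one further set $D(*)$, belonging to the *root* $*$. The root has table $\varnothing$ and start stack $Z^\omega$, and never has a successor. Its stacks end in $\langle\varnothing,Z\rangle^\omega$, which is stored implicitly. All its terms are thus proper and long.

**An assertion is admitted to a set $D(\tau)$ or $D(*)$ only if all its loose parts have length at most $3d$.**

Consider an admitted shape assertion $A:T$ with $T$ long. If $T$ has no segment, regard its bottom symbol $X$ as $\langle\varnothing,X\rangle$. Write

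$$T=q\,\beta\,\langle\rho,\alpha\rangle\,\gamma,$$

where $\beta$ consists of all symbols above the displayed segment, and that segment is the topmost one for which $|\beta\alpha|\ge d$. Either $\beta$ is the loose part or $|\beta|<d$. Erase any annotations in $\beta$. We call

$$\kappa=(\rho,A,q\beta\alpha)$$

the *callee* of the assertion, and $\gamma$ its *base*. Lemma 4 shows that all segments in use belong to the pool, so $\kappa$ is a task.

### 4.3 Rules

Apply the following rules in any order until nothing new can be added. Here $\tau$ is a task or the root, $\sigma$ is its table, and assertions are added to $D(\tau)$.

**Start.** For the root, add $q_1Z^\omega\approx q_2Z^\omega$. For a task $(\sigma,A,U)$, annotate each stack symbol $X$ of $U$ as $\langle\varnothing,X\rangle$, and add:

- $B:U\cdot v$ for every shape test $(v,B)$ of $A$;
- $U\cdot v\approx U\cdot w$ for every equality test $(v,w)$ of $A$;
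- $\bot$ if $A$ and the head of $U$ have different outputs.

**Step.** If $S\approx T$ is in $D(\tau)$ and both terms are proper, add:

- $S\cdot a\approx T\cdot a$ for every letter $a$;
- $\operatorname{head}(S):T$ and $\operatorname{head}(T):S$;
- $\bot$ if the two heads have different outputs.

**Lookup.** If $x\approx T$ is in $D(\tau)$ and $x\in\operatorname{dom}\sigma$, add $\sigma(x)\approx T$.

The next three rules apply to every shape assertion in $D(\tau)$ whose term is long. Let its callee be $\kappa=(\rho,A,q\eta)$ and its base be $\gamma$.

**Table.** Add $x\gamma\approx\rho(x)\gamma$ for every $x\in\operatorname{dom}\rho$.

**Return.** For every short $e\in D(\kappa)$, make all stack symbols of $e$ loose and add $e\gamma$.

**Retry.** If $\kappa^+$ exists, add $A:q\langle\kappa^+,\eta\rangle\gamma$.

The last rule creates tables.

**Extend.** Let $\tau=(\sigma,A,q\eta)$ be a task of rank $k$ with no successor. Suppose that $D(\tau)$ contains $x\approx H$, where $x$ is an exit outside $\operatorname{dom}\sigma$ and $H$ is proper. Choose one such equation. Create the table $\tau^+$ from a copy of $\sigma$ by adding $x\mapsto H$ and reannotating every entry as follows.

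1. Merge its segments of rank at most $k+1$, if any, into one segment with table $\tau^+$.
2. Absorb its loose part into its top segment. If there is no segment, make the loose part a segment with table $\tau^+$.

Add to the pool all segments of the resulting entries, the segment $\langle\tau^+,\eta\rangle$, and all their suffixes.

**Answer.** When no rule adds anything, answer "equivalent" if and only if $\bot\notin D(*)$.

## 5. The size of the computation

**Lemma 4.** The following properties hold throughout the computation.

(a) Every segment in an assertion or table entry belongs to the pool.

(b) Read from the bottom, the segments of a term in $D(\tau)$ consist of rank-zero segments spelling a suffix of the start stack of $\tau$, followed by segments of strictly increasing positive ranks. Either part may be empty.

(c) The segment ranks in an entry of a table $\rho$ increase strictly from the bottom and are all at least $\operatorname{rank}\rho$.

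*Proof.* We use induction on the computation. Property (a) holds because the pool is closed under suffixes, and Extend inserts all new segments, including the one used by Retry.

Start, moves and Lookup preserve (b). Return only puts loose symbols on a base or makes moves on it. If Table adds anything, then $\rho$ has positive rank. All segments of the base have smaller rank, so (c) shows that $\rho(x)\gamma$ satisfies (b). The term $x\gamma$ arises by moves on the base. In Retry, the new segment has higher rank than every segment of the base.

In Extend, the segments of rank at most $k+1$ form a bottom part of each entry, by (b) and (c). Merging them is therefore well defined and establishes (c) for the new table. ∎

Put

$$c=|Q|^2|\Gamma|(|\Gamma|+1)^{3d},\qquad z_0=c|\Gamma|+K+6d,\qquad z_j=z_0^{\,7^j}.$$

Each pool segment gives rise to at most $c$ tasks. The next lemma is the source of the elementary bound.

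**Lemma 5.** For $0\le j\le K$, each of the following is always at most $z_j$:

- the number of pool segments of rank at most $j$;
- the length of each such segment;
- the number of tasks of rank at most $j$.

*Proof.* No segment of rank zero is ever added, so the claim holds for $j=0$. Let $j\ge1$ and put $z=z_{j-1}$. Note that $z\ge c$, $z\ge K+1$ and $z\ge6d$.

Extending a task of rank $k$ adds only segments of rank at least $k+1$. Thus segments of rank $j$ are added only when a task of rank less than $j$ is extended. Each task is extended at most once, so there are at most $z$ such events.

A segment of rank $j$ added in one of these events is made from at most:

- one loose part, of length at most $3d$;
- one previously existing segment of rank $j$;
- $j-1$ segments of positive rank less than $j$, each of length at most $z$;
- a suffix of the task's start stack, of length at most $3d+z$.

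This follows from Lemma 4 and the definition of Extend. In particular, no segment of rank greater than $j$ contributes.

Each event therefore increases the maximum length of a rank-$j$ segment by at most $Kz+6d\le z^2$. This maximum never exceeds $z^3$.

Each event adds at most $K+1$ segments of rank $j$, together with their suffixes. Hence there are at most $z(K+1)z^3\le z^5$ segments of rank $j$, and at most $cz^5\le z^6$ tasks of rank $j$. Including the lower ranks, all three quantities are at most $z^7=z_j$. ∎

Let $N=z_K$. By Lemma 4, a proper term in a given set $D(\tau)$ is specified by a state, a loose part, at most $K$ pool segments, and a suffix of the start stack. There are $N^{O(K)}$ possibilities. This includes the root, whose start stack has only one suffix.

Call the addition of one assertion, or the creation of one table, a *stage*. There are at most $N$ tasks, so the number of stages is bounded by a number $R$ with

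$$R=N^{O(K)},\qquad \log R\le 2^{O(K)}\,m\log s. \tag{7}$$

Exhaustive search finds an applicable rule, or establishes that none remains, in time $N^{O(K)}$. The algorithm therefore terminates in time $N^{O(K)}$.

## 6. Soundness

We prove a quantitative form of soundness, which also bounds the length of distinguishing words.

For an environment $\delta$, the *value* of a task or table measures how far its assumptions hold. Put $\operatorname{val}_\delta(\varnothing)=\infty$. For $\tau=(\sigma,A,U)$, put

$$\operatorname{val}_\delta(\tau)=\min\bigl(\operatorname{val}_\delta(\sigma),\operatorname{lev}_\delta(A:U)\bigr).$$

If $\tau^+$ exists, put $\operatorname{val}_\delta(\tau^+)=\operatorname{val}_\delta(\tau)$. This is a recursion on rank. For the root, independently of $\delta$, put

$$\operatorname{val}_\delta(*)=L:=\operatorname{lev}([\![q_1Z^\omega]\!],[\![q_2Z^\omega]\!]).$$

The *strength* $\operatorname{str}_\delta(e)$ of an annotated assertion is the minimum of the following numbers:

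- its level $\operatorname{lev}_\delta(e)$;
- the value $\operatorname{val}_{\gamma\delta}(\rho)$, for each occurrence of a segment $\langle\rho,\alpha\rangle$ in $e$, where $\gamma$ is the stack below that occurrence.

**Lemma 6.** After $t$ stages, the following hold for every environment $\delta$.

(a) If $e\in D(\tau)$, then $\operatorname{str}_\delta(e)\ge\operatorname{val}_\delta(\tau)-2^td$.

(b) If $e$ is an equation of a table $\rho$, then $\operatorname{str}_\delta(e)\ge\operatorname{val}_\delta(\rho)-2^td$.

*Proof.* Both statements are vacuous at $t=0$. Suppose that they hold with loss $g=2^td$, and consider the next stage, performed for $\tau$ with table $\sigma$. Put $b=\operatorname{val}_\delta(\tau)-g$. All existing assertions of $D(\tau)$ have strength at least $b$. It suffices to show that the new assertion, or each equation of the new table, has strength at least $b-g$.

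*Start.* The root equation has level $L$. For a task, the test assertions have level at least $\operatorname{val}_\delta(\tau)-d$, by Lemma 3(a) and (5). The assertion $\bot$ is added only if $\operatorname{val}_\delta(\tau)=0$. All segments carry the empty table.

*Step.* Reading a letter lowers the level by at most one. The shape assertions have level at least $b$, by Lemma 2(a). If $\bot$ is added, the premise has level zero, so $b\le0$ and $-1\ge b-g$. Surviving segments have the same stacks below them.

*Lookup.* Since $\operatorname{val}_\delta(\sigma)\ge\operatorname{val}_\delta(\tau)$, both $x\approx\sigma(x)$ and $x\approx T$ have strength at least $b$. So does $\sigma(x)\approx T$.

*Table, Return and Retry.* Let the callee be $\kappa=(\rho,A,q\eta)$ and the base be $\gamma$. The strength of the calling assertion gives

$$\operatorname{val}_{\gamma\delta}(\rho)\ge b,\qquad \operatorname{lev}_{\gamma\delta}(A:q\eta)\ge b.$$

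Thus $\operatorname{val}_{\gamma\delta}(\kappa)\ge b$. Apply the induction hypothesis in the environment $\gamma\delta$. The equations of $\rho$ and the assertions of $D(\kappa)$ have strength at least $b-g$ there. The segments inherited from $\gamma$ contribute values at least $b$. Together with (6), this settles Table and Return.

Retry leaves the level unchanged, and its new segment contributes $\operatorname{val}_{\gamma\delta}(\kappa^+)\ge b$.

*Extend.* Before reannotation, all equations of the new table have strength at least $b$. Reannotation changes no level. A segment with table $\tau^+$ lies at the bottom of its entry and contributes $\operatorname{val}_\delta(\tau^+)=\operatorname{val}_\delta(\tau)$. Every other segment keeps its table and the underlying stack below it. ∎

Applying Lemma 6 to $\bot$, whose level is $-1$, gives the following.

**Corollary 7.** If $\bot\in D(*)$, then $L<2^Rd$. In particular, the automata are inequivalent.

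## 7. Completeness

**Lemma 8.** If $L<\infty$, then $\bot\in D(*)$ when the algorithm stops.

*Proof.* Consider the final state of the algorithm. Call $(\tau,\delta)$ a *failure of order* $\ell\in\mathbb N$ if $\tau=(\sigma,A,U)$ is a task, $\delta$ is an environment, and:

- **(F1)** $\tau$ has no successor;
- **(F2)** $\operatorname{lev}_\delta(A:U)=\ell$;
- **(F3)** every equation of $\sigma$ and every short assertion of $D(\tau)$ has level at least $\ell$ in $\delta$.

If $L<\infty$ and $\bot\notin D(*)$, also call the root, with any environment, a failure of order $L+1$. It satisfies (F1) and (F3), because its table is empty and its only possible short assertion is $\bot$.

We show that there are no failures. Otherwise, choose a failure $(\tau,\delta)$ of least order $\ell$. Let $\sigma$ be its table and put $D=D(\tau)$. Levels below are taken in $\delta$ unless indicated otherwise. By (F3), $\bot\notin D$.

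Call an assertion *fresh* if its loose parts have length at most $2d$. Every assertion produced by Start, Table or Return is fresh, and hence admitted. Indeed, each of its nonempty loose parts either comes from a short term or is created by reading fewer than $d$ letters.

**Claim 1.** If $D$ contains a fresh equation of level $j<\ell$, then $D$ contains a shape assertion of level at most $j$.

Suppose that all shape assertions in $D$ have level greater than $j$. Let the equation be $S\approx T$, and let $u=a_1\cdots a_j$ separate its two sides.

For $t=0,\dots,j$, we construct an equation $S_t\approx T_t$ in $D$ between proper terms with behaviours

$$[\![S]\!]_\delta/(a_1\cdots a_t)\quad\text{and}\quad[\![T]\!]_\delta/(a_1\cdots a_t).$$

At time $0$, begin with $S\approx T$. At time $t>0$, begin with $S_{t-1}\cdot a_t\approx T_{t-1}\cdot a_t$. We check below that this equation respects the bound on loose parts, so Step puts it in $D$.

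The equation has level $j-t<\ell$. By (F3) it is not short, so at least one side is proper. If the other side is an exit, that exit belongs to $\operatorname{dom}\sigma$, since otherwise Extend would apply. (The root has no exits.) Lookup then replaces the exit by a proper term with empty loose part.

This replacement changes the behaviour of that side only on words of length at least $\ell$, by (F3). Accordingly, the displayed description of the behaviours of $S_t,T_t$ is required only on words of length at most $j-t$. This requirement is preserved by both Step and Lookup. It implies that $S_t\approx T_t$ has level $j-t$ and is separated by $a_{t+1}\cdots a_j$.

We now check the bound on loose parts at time $t>0$, given the construction at earlier times. For each $r<t$, Step puts $\operatorname{head}(S_r):T_r$ in $D$. Its level is greater than $j$. By Lemma 2(b), a prefix of $a_{r+1}\cdots a_j$ of length at most $m$ pops the head of $S_r$.

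Put $t_0=0$. As long as $t_i<t$, let $t_{i+1}$ be the time at which the head of $S_{t_i}$ has been popped. Then $0<t_{i+1}-t_i\le m$, and no Lookup occurs on this side strictly between those times. Popping a head does not lengthen the loose part, and neither do subsequent silent moves or Lookup. So the loose part has length at most $2d$ at every $t_i<t$.

The last such $t_i$ is at most $m$ letters before $t$. The loose part at time $t$ therefore has length at most $2d+2m\le3d$. The same argument applies to the other side, which completes the construction.

The heads of $S_j$ and $T_j$ have different outputs. Step gives $\bot\in D$, a contradiction. This proves Claim 1.

**Claim 2.** $D$ contains a shape assertion of level less than $\ell$.

Start produces a fresh assertion of level less than $\ell$. For the root, this is the initial equation. For a task, the outputs compared by Start agree because $\bot\notin D$, so Lemma 3(b) supplies the assertion. If it is an equation, apply Claim 1. This proves Claim 2.

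Let $j<\ell$ be the least level of a shape assertion in $D$. By (F3), every shape assertion of level $j$ has a long term and hence a callee. Choose one whose callee $\kappa=(\rho,A,q\eta)$ has the largest rank, and let $\gamma$ be its base. We verify that $(\kappa,\gamma\delta)$ is a failure of order $j$.

*(F1).* If $\kappa^+$ existed, Retry would put $A:q\langle\kappa^+,\eta\rangle\gamma$ in $D$. This assertion still has level $j$. Since $|\eta|\ge d$, its callee is $(\kappa^+,A,q\eta)$, which has larger rank. This contradicts our choice.

*(F2).* By (6), $\operatorname{lev}_{\gamma\delta}(A:q\eta)=j$.

*(F3).* Let $e$ be an equation of $\rho$ or a short assertion of $D(\kappa)$. Table or Return puts $e\gamma$ in $D$ as a fresh assertion, so it is not $\bot$. If it is a shape assertion, its level is at least $j$ by the choice of $j$. If it is an equation, its level is at least $j$ by Claim 1 and the choice of $j$. By (6), $\operatorname{lev}_{\gamma\delta}(e)\ge j$.

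We have found a failure of order $j<\ell$, a contradiction. ∎

## 8. Proof of the theorem

Apply Lemma 1 and run the algorithm of Section 4. By Corollary 7 and Lemma 8, it derives $\bot$ at the root exactly when the languages differ. In that case they differ on a word of length less than $2^Rd$.

By (7), both $R$ and the running time on the normalized system are at most

$$2^{\,2^{O(K)}\,m\log s}.$$

We have $s=n^{O(1)}$, and (1) gives $m\le2^{n^{O(1)}}$.

In general, (4) gives $K\le2^{n^{O(1)}}$. The running time is then $\exp_3(n^{O(1)})$, and $2^Rd\le\exp_4(n^{O(1)})$.

For real-time automata, $K=|Q|=n^{O(1)}$. The running time is then $\exp_2(n^{O(1)})$, and $2^Rd\le\exp_3(n^{O(1)})$. ∎

The same estimate gives doubly exponential time in the presence of ε-moves whenever the shortest popping words of the normalized system have polynomial length. We do not claim that these bounds are optimal. Whether DPDA equivalence is in P remains open.
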